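\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dm}{\,\mathrm{d}\mathfrak{m}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

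\title{The circular law for random quantum channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting spectral distribution of non-self-adjoint random quantum channels on $n\times n$ matrices with $d$ Kraus operators. The Kraus operators may be the blocks of a Haar isometry, independent Ginibre matrices, independent Haar unitaries, or more general bi-unitarily invariant matrices. When $d$ tends to infinity with $n$, at any speed, the eigenvalues multiplied by $\sqrt d$ obey the circular law. This proves a conjecture of Lancien, Oliveira Santos and Youssef, whose case $d=n^2$ goes back to Bruzda, Cappellini, Sommers and \.Zyczkowski. When $d$ is fixed and large enough, the limit is the Brown measure of a sum of tensor squares. For Haar unitaries it is the oriented Kesten--McKay law.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

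The evolution of an open quantum system with $n$ levels is modelled by a quantum channel, that is, a completely positive linear map on $M_n(\CC)$ which preserves the trace. Completely positive maps are those of the form
\begin{equation}\label{eq:kraus}
\Phi(X)=\sum_{i\in[d]}K_iXK_i^*,
\end{equation}
where $[d]=\{1,\ldots,d\}$. The $K_i\in M_n(\CC)$ are called Kraus operators, and the trace is preserved exactly when $\sum_iK_i^*K_i=\Id$. As an operator on a space of dimension $n^2$, the map $\Phi$ has matrix $\sum_iK_i\otimes\overline K_i$. We are interested in its $n^2$ complex eigenvalues when the $K_i$ are random and $n$ is large.

For the usual random models, the leading eigenvalue is separated from the others, which have modulus $O(1/\sqrt d)$. See \cite{Hastings,Pisier} for Haar unitaries, \cite{GJN} for blocks of a Haar isometry and \cite{LPG} for Ginibre matrices. Concerning the bulk, Bruzda, Cappellini, Sommers and \.Zyczkowski \cite{BCSZ} predicted that for a Haar isometry with $d=n^2$ the eigenvalues fill a disc uniformly; see also \cite{KNPPZ}. Aubrun and Nechita \cite{AN} obtained the quarter-circle law for the singular values of the Ginibre model with $d$ of order $n^2$.

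Lancien, Oliveira Santos and Youssef \cite{LOSY} treated Hermitian Kraus operators. They found the semicircle law when $d\to\infty$, and the law of a sum of tensor squares of free variables when $d$ is fixed. The underlying central limit theorem has since been extended in \cite{LOSY2,Skoufranis,NP}. These are results on moments, and moments do not determine the eigenvalue distribution of a non-normal matrix. It is conjectured in \cite[Section 1]{LOSY} that the circular law holds in every regime $d=d(n)\to\infty$, for the isometry model, the Ginibre model and more general ones. The case of Haar unitaries is singled out in \cite[Section 5]{LOSY}.

For non-normal matrices without tensor structure there has been much recent progress. After the quadratic case \cite{CGH}, convergence to the Brown measure was proved for polynomials in Ginibre matrices by Han \cite{Han1}, for polynomials in GUE matrices by Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ}, and for polynomials in Wigner matrices by Han \cite{Han2}. These works rest on least singular value bounds for pencils $\sum_iA_i\otimes X_i$ with a fixed number of deterministic coefficients $A_i$ of fixed size. In a channel, both tensor factors grow, each determines the other, and the number of terms may diverge. To our knowledge, the circular law was not known for any of the three models in any regime.

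We prove the conjecture, together with a counterpart for fixed $d$. The precise and more general statement is Theorem \ref{thm:main}.

\begin{theorem}[Informal statement]
Let $K_1,\ldots,K_d$ be the blocks of a Haar isometry $\CC^n\to\CC^{dn}$, or let $\sqrt dK_1,\ldots,\sqrt dK_d$ be independent Ginibre matrices or independent Haar unitaries. Define $\Phi$ by \eqref{eq:kraus} and let $n\to\infty$.
\begin{itemize}
\item If $d$ is fixed and exceeds an absolute constant, the spectral distribution of $\sqrt d\,\Phi$ converges to the Brown measure of its free limit.
\item If $d=d(n)\to\infty$, the spectral distribution of $\sqrt d\,\Phi$ converges to the uniform distribution on the unit disc.
\end{itemize}
\end{theorem}

By Girko's Hermitization \cite{BC}, the problem is to control the small singular values of $\sqrt d\,\Phi-z$. Each term of $\Phi$ ends with a conjugation by a Haar unitary, which we deform into a conjugation by a nearby invertible matrix. The expected log-determinant is convex along this deformation, so it suffices to study the deformed map. This step is an analogue, for the unitary group, of the complex Gaussian rotation of \cite{CKMYZ}.

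The deformed map depends holomorphically on the deformation, and its derivatives are commutators. An integration by parts bounds the number of small singular values, provided that commutators built from approximate left and right null vectors are not too small. Integration by parts is used in a similar spirit for polynomials in free variables in \cite{CS,MSW}, and derivatives of the determinant control the inverse in \cite{Han2}.

Most of the work lies in the lower bound on these commutators. The obstruction comes from approximate null vectors close to a scalar plus a matrix of low rank. We show that the channel expands ranks, at all scales and in a quantitative way. This is a matrix version of the net arguments that rule out sparse null vectors \cite{RV,GT}, with rank in place of support.

Section \ref{sec:main} fixes the notation and states the theorem, which is proved in Section \ref{sec:proofs}. Section \ref{sec:examples} gives examples and Section \ref{sec:perspectives} lists what is left open.

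\section{Preliminaries and rigorous statement of the main result}\label{sec:main}

\subsection{Preliminaries}
On $M_n(\CC)$ we use $\tau=\frac1n\tr$, the norms $\|X\|_p=\tau(|X|^p)^{1/p}$ and the inner product $\langle X,Y\rangle=\tau(X^*Y)$. We set
\[
N=n^2,\qquad X^\circ=\Pi^\perp X=X-\tau(X)\Id .
\]
For a matrix, or a linear map on $M_n(\CC)$, we write $\|\cdot\|$ for the operator norm, $\|\cdot\|_\HS$ for the unnormalized Hilbert--Schmidt norm and $s_1\ge s_2\ge\cdots$ for the singular values. The trace of a linear map is $\Tr$, and $P_E$ is the orthogonal projection onto $E$. A Ginibre matrix has independent centered complex Gaussian entries of variance $1/n$. A standard Gaussian matrix has variance $1$ instead.

For a linear map $T$ on $M_n(\CC)$, let $\mu_T$ and $\nu_T$ be the empirical distributions of its $N$ eigenvalues and of its $N$ singular values. For an element $x$ of a tracial von Neumann algebra, let $\nu_x$ be the distribution of $|x|$. The Brown measure \cite{Brown} of $x$ is the unique probability measure $\mu_x$ such that
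\begin{equation}\label{eq:brown}
\int\log|z-\zeta|\dd\mu_x(\zeta)=\int\log s\dd\nu_{x-z}(s),\qquad z\in\CC.
\end{equation}
It is supported in the spectrum of $x$. For a standard circular element it is the uniform distribution $\mu_{\mathrm{circ}}$ on the unit disc \cite{HL}. We refer to \cite{NS} for freeness and $R$-diagonal elements.

We use the following known facts.
\begin{enumerate}[label=(F.\arabic*)]
\item\label{F1} Let $F$ be a real function on $U(n)^k$ which is $\ell$-Lipschitz for the $\ell^2$-sum of the Hilbert--Schmidt norms. Under Haar measure, $\Prob(|F-\E F|\ge s)\le2e^{-cns^2/\ell^2}$, with $c$ absolute \cite[Theorem 5.17]{Meckes}.
\item\label{F2} If $k+l\le m$, a $k\times l$ corner of a Haar unitary of size $m$ has density
\[
\pi^{-kl}\prod_{j\in[l]}\frac{(m-j)!}{(m-k-j)!}\;\det(\Id-\Theta^*\Theta)^{m-k-l}\,\mathbf 1_{\|\Theta\|<1},
\]
see \cite[Section 3.8]{Forrester}. If $k+l\le m/2$, this is at most $(m/\pi)^{kl}e^{-m\|\Theta\|_\HS^2/2}$, which is $2^{kl}$ times the density of a Gaussian matrix with entries of variance $2/m$.
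\item\label{F3} Take finitely many deterministic matrices $D_i\succeq0$, bounded in norm and with limiting spectral distributions, and independent Haar unitaries $U_i,V_i$. Then the $U_iD_iV_i$ converge in $*$-moments, in probability, to $*$-free $R$-diagonal elements \cite[Chapter 4]{HP}.
\item\label{F4} If the $w_i$ are $*$-free and centered, then $\|\sum_iw_i\otimes b_i\|\le3(\sum_i\|w_i\|^2\|b_i\|^2)^{1/2}$ for all bounded operators $b_i$. This follows from the operator-valued form of Voiculescu's inequality \cite[Proposition 7.1]{Junge}.
\end{enumerate}
We also use the Hoffman--Wielandt inequality $\sum_j|s_j(A)-s_j(B)|^2\le\|A-B\|_\HS^2$, and the volumetric bound: for $\delta\le1$, a subset of the unit ball of a normed space of real dimension $m$ contains a $\delta$-net of itself with at most $(3/\delta)^m$ points.

\subsection{Rigorous results}
Let $d=d(n)$ and $\kappa\ge1$. Consider random matrices $W_1,\ldots,W_d\in M_n(\CC)$ with the following properties.
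\begin{enumerate}[label=(\textbf{A.\arabic*})]
\item\label{A1} For all deterministic unitaries $U_i,V_i$, the families $(U_iW_iV_i)_{i\in[d]}$ and $(W_i)_{i\in[d]}$ have the same law.
\item\label{A2} $\frac1d\sum_{i}\tau(W_i^*W_i)^2\to1$ in probability.
\item\label{A3} $\frac1d\sum_{i}\|W_i\|^6\le\kappa$ with probability tending to $1$.
\end{enumerate}
The $W_i$ need not be independent or identically distributed. We take $K_i=W_iQ/\sqrt d$ in \eqref{eq:kraus}, with one of two choices.
\begin{itemize}
\item \emph{The invariant model.} The $W_i$ satisfy \ref{A1}--\ref{A3} and $Q=\Id$.
\item \emph{The isometry model.} The $W_i$ are independent Ginibre matrices and $Q=(\frac1d\sum_iW_i^*W_i)^{-1/2}$. Then the $K_i$ are the blocks of a Haar isometry. The $W_i$ satisfy \ref{A1}--\ref{A3} with $\kappa=65$, because $\|W_1\|\to2$ and $\tau(W_1^*W_1)\to1$ in every $L^p$.
\end{itemize}

\begin{theorem}\label{thm:main}
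There is a constant $d_0$, depending only on $\kappa$, such that the following holds in both models as $n\to\infty$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{part1} Let $d\ge d_0$ be fixed, and suppose that the spectral distribution of each $|W_i|$ converges weakly in probability to a deterministic law $\mu_i$. Let $w_1,\ldots,w_d$ be $*$-free $R$-diagonal elements with $\nu_{w_i}=\mu_i$. Put $q=1$ in the invariant model and $q=(\frac1d\sum_iw_i^*w_i)^{-1/2}$ in the isometry model. Then $\mu_{\sqrt d\Phi}$ converges weakly, in probability and in expectation, to the Brown measure of
\[
x_d=\frac1{\sqrt d}\sum_{i\in[d]}w_iq\otimes w_iq .
\]
\item\label{part2} If $d=d(n)\to\infty$, then $\mu_{\sqrt d\Phi}$ converges weakly, in probability and in expectation, to $\mu_{\mathrm{circ}}$.
\end{enumerate}
\end{theorem}

\section{Proofs}\label{sec:proofs}

The two parts are proved together. Unless stated otherwise, $c,C>0$ depend only on $\kappa$ and may change from line to line. We assume that $n$ is large and that $d\ge d_0$, where $d_0=d_0(\kappa)$ will be increased finitely many times.

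By \ref{A1} we may write $W_i=U_iD_iV_i$. Here $D_i\succeq0$ is diagonal, and the $U_i,V_i$ are independent Haar unitaries, independent of $D=(D_i)$. Note that $Q$ depends only on $(D,V)$. For invertible matrices $h=(h_i)_{i\in[d]}$, define
\begin{equation}\label{eq:deformed}
\begin{gathered}
S_iX=U_ih_iD_iV_i\,X\,V_i^*D_ih_i^{-1}U_i^*,\qquad T_iX=S_i(QXQ),\\
S=\frac1{\sqrt d}\sum_{i\in[d]}S_i,\qquad T^h=\frac1{\sqrt d}\sum_{i\in[d]}T_i .
\end{gathered}
\end{equation}
When all the $h_i$ equal $\Id$, the map $T^h$ is $T:=\sqrt d\,\Phi$.

If $\mathcal M_i$ are linear maps with traceless values, jointly independent of $U$, then the maps $U_i\mathcal M_i(\cdot)U_i^*$ are conditionally independent and centered. Hence
\begin{equation}\label{eq:orth}
\frac1N\E\Big\|\frac1{\sqrt d}\sum_iU_i\mathcal M_i(\cdot)U_i^*\Big\|_\HS^2\le\frac1d\sum_i\E\|\mathcal M_i\|^2 .
\end{equation}

For a matrix $X$, set
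\[
\rho_k(X)=\min_{\lambda\in\CC}s_k(X-\lambda).
\]
Let $\cI$ be the set of indices $i$ such that $\|D_i\|\le2\sqrt\kappa$ and $\tau(D_i^2)\ge1/2$. In the isometry model we also require $\rho_{\lceil n/5\rceil}(D_i^2)\ge1/2$. Let $\cG$ be the event that
\begin{gather}
\frac1d\sum_i\|D_i\|^6\le\kappa,\qquad|\cI|\ge\frac d{64\kappa^2},\label{eq:goodD}\\
\|Q\|\le2,\qquad\|Q^{-1}\|\le2.\label{eq:goodQ}
\end{gather}
It depends only on $(D,V)$, and $\Prob(\cG)\to1$. Indeed, in the invariant model, the first bound in \eqref{eq:goodD} implies that indices outside $\cI$ contribute at most $1/4+1/4$ to the average in \ref{A2}. Each index in $\cI$ contributes at most $16\kappa^2/d$. In the isometry model, each index belongs to $\cI$ with probability tending to $1$, since the Marchenko--Pastur law gives mass greater than $1/5$ to both $[0,1/2]$ and $[3/2,4]$. Moreover $\|Q-\Id\|\le C/\sqrt d$ with probability tending to $1$, by the standard bounds on the extreme singular values of a $dn\times n$ Gaussian matrix \cite[Chapter 6]{AS}.

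Let $x=x_d$ in part \ref{part1}, and let $x$ be a standard circular element in part \ref{part2}. By \ref{F4}, \ref{A3} and \eqref{eq:goodQ}, we have $\|x\|<R:=13\kappa$. The first lemma adapts the moment computation of \cite{LOSY}.

\begin{lemma}\label{lem:sv}
For every $z\in\CC$, $\nu_{T-z}$ converges weakly in probability to $\nu_{x-z}$.
\end{lemma}

\begin{proof}
Here $h_i=\Id$. By conditioning and passing to subsequences, we may take $D$ deterministic. For $e_j\in\{1,*\}$ we have
\begin{equation}\label{eq:words}
\frac1N\Tr\big(S_{i_1}^{e_1}\cdots S_{i_p}^{e_p}\big)=\big|\tau\big(W_{i_1}^{e_1}\cdots W_{i_p}^{e_p}\big)\big|^2,
\end{equation}
and the same holds for $T_i$ and $W_iQ$.

Let $d$ be fixed. By \ref{F3} and polynomial approximation of $Q$, the family $(W_iQ)$ converges in $*$-moments to $(w_iq)$. The limiting moments are real, since the law of the matrices is invariant under entrywise conjugation. So $T$ converges in $*$-moments to $x_d$, which gives the claim.

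Let $d\to\infty$. A perturbation of rank one does not affect the limit. Since $\|Q-\Id\|\to0$ in probability, \eqref{eq:orth} and the Hoffman--Wielandt inequality then allow us to replace $T$ by $\Pi^\perp S$. For $t\ge1$, let $J=\{i:\|D_i\|\le t\}$ and $\Delta=d^{-1/2}\sum_{i\in J}\Pi^\perp S_i$. By \eqref{eq:orth}, $\frac1N\E\|\Pi^\perp S-\Delta\|_\HS^2\le\kappa/t^2$. Along a subsequence, $\frac1d\sum_{i\in J}\tau(D_i^2)^2$ tends to some $v\in[1-\kappa/t^2,1]$. As $t$ is arbitrary, it suffices to prove that $\Delta$ converges in $*$-moments to $\sqrt v\,x$.

Expand $\E\frac1N\Tr(\Delta^{e_1}\cdots\Delta^{e_p})$. The summands of $\Delta$ are independent, centered and bounded. Terms in which some index occurs exactly once therefore vanish, and the remaining terms that are not pairings contribute $O(d^{-1/2})$. In a pairing we may drop the projections $\Pi^\perp$ at a cost $O(1/N)$ and use \eqref{eq:words}. By \ref{F3}, the right-hand side of \eqref{eq:words} is asymptotically $\prod\tau(D_i^2)^2$, with one factor per pair, if the pairing is noncrossing and each pair joins a starred letter to an unstarred one. Otherwise it tends to $0$. This is uniform in the indices, because every bounded sequence of positive matrices has a subsequence with a limiting spectral distribution. Summing gives the $*$-moment of $\sqrt v\,x$.

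The expected squared modulus of the trace expands in the same way over pairings of $2p$ positions. A pairing that links the two traces leaves an index occurring once in each word, and contributes $o(1)$ by \ref{F3}. So the variance tends to $0$.
\end{proof}

\subsection{Rank expansion}\label{sec:rank}
For a $k\times l$ matrix $M$ with $l\le k$, let $g(M)=\det(M^*M)^{1/(2l)}$ be the geometric mean of its singular values.

\begin{lemma}\label{lem:gauss}
Let $l\le k/2$. Let $M$ be a $k\times l$ matrix whose columns are adapted to a filtration. Suppose that each column is, given the past, complex Gaussian with arbitrary mean and covariance $\succeq\Id$. Then, with $C$ absolute,
\[
\E\,g(M)^{-kl/2}\le(C/\sqrt k)^{kl/2}.
\]
Moreover, if $\Theta$ is a $k\times l$ corner of a Haar unitary of size $m\ge2(k+l)$ and $M_0$ is deterministic, then $\Prob(g(M_0+\Theta)\le\delta)\le(C\delta\sqrt{m/k})^{kl/2}$ for all $\delta>0$.
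\end{lemma}

\begin{proof}
The number $g(M)^l$ is the product of the distances from each column to the span of the previous ones. Given the past, such a distance is the norm of a vector in $\CC^j$, $j\ge k/2$, whose density is at most $\pi^{-j}$. It is at most $s$ with probability at most $\min(1,s^{2j}/j!)\le(2es^2/k)^{k/2}$. So its moment of order $-k/2$ is at most $(C/\sqrt k)^{k/2}$, and successive conditioning gives the first claim. The second follows from \ref{F2} and Markov's inequality.
\end{proof}

In the rest of this subsection and in the next, $D$ is fixed and satisfies \eqref{eq:goodD}. The $h_i$ are fixed with $\|h_i-\Id\|\le4\sigma_0$, where $\sigma_0=\sigma_0(\kappa)\le1/8$ is chosen below. Probabilities refer to $U$ and $V$. We have
\begin{equation}\label{eq:normS}
\|S\|\le C\sqrt d,\qquad\tau(S\,\Id)=\tau(S^*\Id)=\frac1{\sqrt d}\sum_i\tau(D_i^2)\ge c\sqrt d .
\end{equation}

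For $1\le k\le n/2$, let
\[
\cZ_k=\{Z:\operatorname{rank}Z<k\},\qquad\cR_k=\CC\,\Id+\cZ_k,\qquad\eps_k(X)=\dist(X,\cR_k),
\]
where distances are in $\|\cdot\|_2$. Truncating a singular value decomposition gives $\eps_k(X)\le\rho_k(X)$ and $\dist(X,\cZ_k)\le s_k(X)$. Restricting $X$ to the kernel of $X-\lambda$ gives
\begin{equation}\label{eq:scalar}
|\lambda|\le2\|X\|_2\qquad\text{whenever }\operatorname{rank}(X-\lambda)\le n/2.
\end{equation}
In particular $\cZ_k$ and $\cR_k$ are closed cones, so a point nearest to $X$ in either of them exists and has norm at most $\|X\|_2$.

\begin{proposition}\label{prop:rank}
There is $\alpha=\alpha(\kappa)\in(0,1/16]$ such that the following holds with probability at least $1-d^{-n}$. For all $1\le k\le\alpha n$ and all $X\in\cR_{2k}$ with $\|X\|_2\le1$,
\[
\eps_{2k}(SX)\ge\frac cd\,\eps_k(X)^{5/4}.
\]
If \eqref{eq:goodQ} holds, the same is true with $(T^h)^*$ in place of $S$.
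\end{proposition}

\begin{proof}
Write $S_iX=A_iV_iXV_i^*B_i^*$, where $A_i=U_ih_iD_i$ and $B_i=U_i(h_i^{-1})^*D_i$. Both are within $C\sigma_0$ of $U_iD_i$ when $i\in\cI$.

\emph{Step 1: choice of indices.} Let $p=\lfloor c_0n\rfloor$, with $c_0\le1/8$ small. Let $C_i$ be the $2p\times n$ matrix formed by rows $1,\ldots,p$ of $A_i$ and rows $p+1,\ldots,2p$ of $B_i$. For $i\in\cI$ and a unit vector $y$, the variable $|D_iU_i^*y|^2$ has mean at least $1/2$. By \ref{F1}, $|D_iU_i^*y|\ge1/2$ except with probability $e^{-cn}$. Take a union bound over a $1/(8\sqrt\kappa)$-net of the unit sphere of $\CC^{2p}$. If $c_0=c_0(\kappa)$ is small, we find that the first $2p$ rows of $U_iD_i$ have all their singular values at least $1/4$, except with probability $e^{-cn}$. For $\sigma_0$ small, this implies
\begin{equation}\label{eq:transversal}
1/8\le s_{2p}(C_i)\le s_1(C_i)\le C.
\end{equation}
Set $r=\lceil480/c_0\rceil$ and $\alpha=\min(c_0/(4r),1/16)$. For $d_0$ large, $|\cI|\ge2r$. Fewer than $r$ indices of $\cI$ then satisfy \eqref{eq:transversal} with probability at most $2^{|\cI|}e^{-cn|\cI|/2}\le d^{-2n}$. We condition on $U$ and assume that \eqref{eq:transversal} holds for $i\in[r]$.

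\emph{Step 2: one matrix.} Fix $X\in\cR_{2k}$ with $\eps_k(X)\ge a>0$, and fix any $M\in M_n(\CC)$. We claim that
\begin{equation}\label{eq:smallball}
\Prob_V\big(\|SX-M\|_2\le\delta\big)\le\big(C\sqrt d\,\delta/a\big)^{120nk},\qquad\delta>0.
\end{equation}
Write $X=\lambda+JZJ^*$, where $J$ is an $n\times4k$ isometry and $Z$ is a $4k\times4k$ matrix of rank less than $2k$. Since $a^2\le\frac1n\sum_{j\ge k}s_j(Z)^2$, we have $s_k(Z)\ge s:=a\sqrt{n/k}$.

Condition on the $V_i$ with $i>r$. The matrices $S_i\Id$ do not depend on $V$. Let $\Gamma_i$ and $\Gamma_i'$ be the upper and lower halves of $C_iV_iJ$. Keeping only rows $1,\ldots,p$ and columns $p+1,\ldots,2p$, the event in \eqref{eq:smallball} implies
\[
\Big\|M_1+\sum_{i\in[r]}\Gamma_iZ\Gamma_i'^*\Big\|_\HS\le\sqrt{dn}\,\delta
\]
for a fixed matrix $M_1$. Now $C_iV_iJ$ is $(C_iC_i^*)^{1/2}$ times a $2p\times4k$ corner of a Haar unitary. By \ref{F2} and \eqref{eq:transversal}, its density is at most $C^{pk}$ times that of a Gaussian matrix with independent entries of variance $C/n$. At the cost of a factor $C^{prk}$, we may therefore take all the $\Gamma_i,\Gamma_i'$ to be such Gaussian matrices, independent of each other.

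Put $l=rk\le p/2$. The matrix $\Id_r\otimes Z$ has at least $l$ singular values $\ge s$. Use its singular value decomposition and the unitary invariance of Gaussian matrices, and condition on the columns attached to the other singular values. It remains to bound
\[
\Prob\big(\|M_2+\Gamma\Sigma\Gamma'^*\|_\HS\le b\big),\qquad b=Cn\sqrt{dn}\,\delta,
\]
where $M_2$ is fixed, $\Gamma,\Gamma'$ are independent standard $p\times l$ Gaussian matrices and $\Sigma\succeq s\,\Id_l$ is diagonal. Given $\Gamma'$, the map $\Gamma\mapsto\Gamma\Sigma\Gamma'^*$ multiplies $2pl$-dimensional volume by at least $(s\,g(\Gamma'))^{2pl}$. A ball of radius $b$ in $\CC^{pl}$ has volume $(\pi b^2)^{pl}/(pl)!$. Since $pls^2\ge cn^2a^2$, the conditional probability is at most
\[
\min\Big(1,\frac{C\sqrt{dn}\,\delta}{a\,g(\Gamma')}\Big)^{2pl}\le\Big(\frac{C\sqrt{dn}\,\delta}{a\,g(\Gamma')}\Big)^{pl/2}.
\]
By Lemma \ref{lem:gauss}, its expectation is at most $(C\sqrt d\,\delta/a)^{pl/2}$. The factor $C^{prk}=C^{pl}$ is absorbed in the constant, and $pl/2\ge120nk$. This proves \eqref{eq:smallball}.

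\emph{Step 3: all matrices.} By \eqref{eq:scalar}, an element of the unit ball of $\cR_{2k}$ has the form $\lambda+AB$, where $|\lambda|\le2$, $A$ is $n\times2k$ with $\|A\|\le1$, and $\|B\|_\HS\le3\sqrt n$. So every subset of this ball contains a $\delta$-net of size at most $(C/\delta)^{10nk}$.

Fix $k$ and $a\in\{2^{-j}:j\ge1\}$, and put $\delta=c_1a^{5/4}/d$. Suppose that some $X$ in the unit ball of $\cR_{2k}$ has $\eps_k(X)\ge a$ and $\eps_{2k}(SX)\le\delta$. Then $\|SX-M\|_2\le\delta$ for some $M\in\cR_{2k}$ with $\|M\|_2\le C\sqrt d$. By \eqref{eq:normS}, the inequality $\|SX-M\|_2\le3\delta$ then holds for one of $(C\sqrt d/\delta)^{20nk}$ deterministic pairs $(X,M)$, all with $X\in\cR_{2k}$ and $\eps_k(X)\ge a$. By \eqref{eq:smallball}, this has probability at most
\[
\Big(\frac{C\sqrt d}\delta\Big)^{20nk}\Big(\frac{C\sqrt d\,\delta}a\Big)^{120nk}\le\big(C'c_1^{100}a^5d^{-30}\big)^{nk}.
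\]
For $c_1$ small, the sum over $a$ and $k$ is at most $d^{-2n}$. This proves the statement for $S$.

Finally, $S_i^*Y=A_i'U_i^*YU_iB_i'^*$ with $A_i'=V_i^*D_ih_i^*$ and $B_i'=V_i^*D_ih_i^{-1}$. So Steps 1 and 2 apply to $S^*$, with the roles of $U$ and $V$ exchanged. We now condition on $V$, which fixes $Q$. Under \eqref{eq:goodQ}, the inequality $\|(T^h)^*Y-M\|_2\le\delta$ implies $\|S^*Y-Q^{-1}MQ^{-1}\|_2\le4\delta$. Hence \eqref{eq:smallball} holds for $(T^h)^*$, with probability taken over $U$, and Step 3 applies unchanged.
\end{proof}

\subsection{Lower bounds on commutators}\label{sec:comm}
We need two bounds. The first applies to matrices far from $\cR_{\lceil\alpha n\rceil}$, and rests on the existence of large off-diagonal corners.

\begin{lemma}\label{lem:corner}
Let $\beta\in(0,1)$, $a\in(0,1]$ and $k=\lfloor\beta n/8\rfloor$. Suppose that $\|Z\|_2\le1$ and $\rho_{\lceil\beta n\rceil}(Z)\ge a$.
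\begin{enumerate}[label=\textup{(\alph*)}]
\item There are orthogonal subspaces $E_0,F_0$ of dimension $k$ with $s_k(P_{F_0}ZP_{E_0})\ge a/3$.
\item Let $E,H$ be orthogonal subspaces of dimension at least $\beta n$, and let $U$ be a Haar unitary. Then, with $c,C$ depending only on $\beta$,
\[
\Prob\big(s_{\lceil cn\rceil}(P_HUZU^*P_E)\le\delta a^2\big)\le(C\delta)^{cn^2},\qquad\delta>0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that a matrix $A$ satisfies $|f^*Ae|\le b$ for all orthonormal pairs $e,f$. Applying this to the pair $(e\pm f)/\sqrt2$, in both orders, gives $|e^*Ae-f^*Af|\le2b$. So $e^*Ae$ is within $2b$ of the normalized trace $\lambda$ of $A$. As $|Ae-(e^*Ae)e|\le b$, we get $\|A-\lambda\|\le3b$.

Now suppose that $e_1,f_1,\ldots,e_j,f_j$ have been chosen, with $j<k$. Let $A$ be the compression of $Z$ to the orthogonal complement of the vectors $e_i,f_i,Ze_i,Z^*f_i$, $i\le j$. For every $\lambda$ we have $\|A-\lambda\|\ge s_{8j+1}(Z-\lambda)\ge a$. So this complement contains an orthonormal pair with $|f_{j+1}^*Ze_{j+1}|\ge a/3$. The resulting matrix $(f_i^*Ze_j)_{i,j\le k}$ is diagonal, and we take $E_0$ and $F_0$ to be the spans of the $e_j$ and of the $f_j$.

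(b) Put $l=\lfloor k/4\rfloor$. Shrinking the subspaces, we may assume $\dim E=l$ and $\dim H=k$. The restriction of $U^*$ to $E$ can be written $B=\Gamma(\Gamma^*\Gamma)^{-1/2}$, with $\Gamma$ a standard $n\times l$ Gaussian matrix. Let $M=(\Id-BB^*)ZB$. Writing $(A\,|\,A')$ for two matrices placed side by side, the Schur complement formula gives
\[
g(M)=g(B\,|\,ZB)^2=\frac{g(\Gamma\,|\,Z\Gamma)^2}{g(\Gamma)^2}\ge\frac a3\,\frac{g(\Lambda)^2}{g(\Gamma)^2},\qquad\Lambda=P_{F_0}\Big(\Gamma\,\Big|\,\frac3aZ\Gamma\Big).
\]
Reveal first the columns of $P_{E_0^\perp}\Gamma$ and then those of $P_{E_0}\Gamma$. By (a), Lemma \ref{lem:gauss} applies to the $k\times2l$ matrix $\Lambda$.

Given $B$, the matrix $P_HU$ vanishes on the range of $B$ and consists of $k$ rows of a Haar unitary on its orthogonal complement. Hence the $k\times l$ matrix $M'=P_HUZU^*|_E$ has the law of $\Theta|M|$, where $\Theta$ is an independent $k\times l$ corner of a Haar unitary of size $n-l$. Outside an event of probability $(C\delta)^{cn^2}$, we have
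\[
g(\Theta)\ge\delta,\qquad g(\Lambda)\ge\delta\sqrt n,\qquad g(\Gamma)\le\sqrt n/\delta.
\]
The first two bounds come from Lemma \ref{lem:gauss}. The third comes from $g(\Gamma)^2\le\|\Gamma\|_\HS^2/l$ and $\E\|\Gamma\|_\HS^{2nl}\le(2nl)^{nl}$. Thus $g(M')\ge a\delta^5/3$.

Since $\|M'\|_\HS^2\le n$, the $j=\lfloor l/2\rfloor$ largest singular values of $M'$ have geometric mean at most $C$. Therefore $s_{j+1}(M')\ge g(M')^2/C\ge ca^2\delta^{10}$. Renaming $\delta$ gives (b).
\end{proof}

With $\alpha$ as in Proposition \ref{prop:rank}, write $\rho=\rho_{\lceil\alpha n\rceil}$. Set $\rho'=\rho$ in the invariant model and $\rho'=s_{\lceil\alpha n\rceil}$ in the isometry model.

\begin{proposition}\label{prop:comm}
With probability at least $1-d^{-n}$, for all $X,Y$ with $\|X\|_2,\|Y\|_2\le1$,
\[
\max_{i\in\cI}\|[S_iX,Y]\|_1\ge c\min\big(\rho'(X),\rho(Y),1\big)^6.
\]
\end{proposition}

\begin{proof}
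Fix $a\in(0,1]$ and $X,Y$ in the unit ball with $\rho'(X),\rho(Y)\ge a$. We first show that for $i\in\cI$,
\begin{equation}\label{eq:onecomm}
\Prob\big(\|[S_iX,Y]\|_1\le\delta a^5\big)\le(C\delta)^{cn^2},\qquad0<\delta\le1.
\end{equation}
We drop the index $i$, and call an event \emph{likely} if it fails with probability at most $(C\delta)^{cn^2}$. Write $S_iX=UZU^*$, where $Z=hZ_0h^{-1}$ and $Z_0=DVXV^*D$. Then $\|Z\|_2\le C$ and $\rho_j(Z)\ge\rho_j(Z_0)/4$ for all $j$. We claim that it is likely that
\begin{equation}\label{eq:rhoZ}
\rho_{\lceil cn\rceil}(Z)\ge c\delta a^2.
\end{equation}
Suppose first that $\rho(X)\ge a/(32\kappa)$. At least $n/(16\kappa)$ diagonal entries of $D$ are $\ge1/2$. Split the corresponding coordinates evenly between two subspaces $E_1$ and $H_1$. Then
\[
\rho_j(Z_0)\ge s_j(P_{H_1}Z_0P_{E_1})\ge\tfrac14s_j(P_{H_1}VXV^*P_{E_1}),
\]
and Lemma \ref{lem:corner}(b) gives \eqref{eq:rhoZ}. Otherwise we are in the isometry model, and $X$ is within $a/(32\kappa)$, in operator norm, of $\lambda+\cZ_{\lceil\alpha n\rceil}$ for some $\lambda$. Since $\rho'(X)\ge a$, we have $|\lambda|\ge a/2$. Then
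\[
\rho_{\lceil n/10\rceil}(Z_0)\ge|\lambda|\,\rho_{\lceil n/5\rceil}(D^2)-a/8\ge a/8,
\]
and \eqref{eq:rhoZ} holds surely.

Condition on $V$ and assume \eqref{eq:rhoZ}. Lemma \ref{lem:corner}(a) gives orthogonal subspaces $E,F$ of dimension $k=\lfloor\alpha n/8\rfloor$ with $s_k(P_FYP_E)\ge a/3$. Let $H=(E+F+YF)^\perp$ and $Z'=UZU^*$. By Lemma \ref{lem:corner}(b), it is likely that
\[
s_{\lceil cn\rceil}(P_HZ'P_F)\ge c\delta^3a^4.
\]
Let $O$ be an independent unitary which is Haar distributed on $F$ and is the identity on $F^\perp$. Then $S_iX$ has the law of $OZ'O^*$. We have $P_HO=P_H$, $O^*P_E=P_E$ and $P_HYO=P_HY$. Therefore
\[
P_H[OZ'O^*,Y]P_E=M_0+(P_HZ'P_F)\,O^*\,(P_FYP_E),
\]
where $M_0$ does not depend on $O$. Take $l=\lfloor c'n\rfloor$ with $c'=c'(\kappa)$ small. Multiplying on the left and on the right by suitable matrices, independent of $O$ and of norms at most $C\delta^{-3}a^{-4}$ and $3/a$, turns the right-hand side into $M_1+\Theta$. Here $M_1$ does not depend on $O$, and $\Theta$ is a $2l\times l$ corner of a Haar unitary of size $k$. The trace norm of $M_1+\Theta$ is at least $l\,g(M_1+\Theta)$, and by Lemma \ref{lem:gauss} it is likely that $g(M_1+\Theta)\ge\delta$. So it is likely that $\|[S_iX,Y]\|_1\ge c\delta^4a^5$. Renaming $\delta$ proves \eqref{eq:onecomm}.

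The events in \eqref{eq:onecomm} are independent for $i\in\cI$. On the unit ball, $\|[S_iX,Y]\|_1$ is $C$-Lipschitz in $X$ and $Y$ for $\|\cdot\|_2$. Take $a=2^{-j}$ with $j\ge1$, put $\delta=c_1a$, and use a net of mesh $cc_1a^6$ in the set of admissible pairs. The probability that some admissible pair has $\max_{i\in\cI}\|[S_iX,Y]\|_1\le c_1a^6/2$ is at most
\[
\Big(\frac C{c_1a^6}\Big)^{4n^2}(Cc_1a)^{cdn^2}.
\]
Choose $c_1$ so that $Cc_1\le1/2$, and then $d_0$ large. The sum over $j$ is at most $d^{-n}$.
\end{proof}

The second bound concerns an average over $i$, and so loses nothing when $d$ is large. First observe that there is $\theta=\theta(\kappa)>0$ such that
\begin{equation}\label{eq:theta}
\|X\|_2=1\ \text{ and }\ \min\big(\|SX\|_2,\|S^*X\|_2\big)\le8R\quad\Longrightarrow\quad\|X^\circ\|_2\ge\theta.
\end{equation}
Indeed, \eqref{eq:normS} gives $c|\tau(X)|\le8R/\sqrt d+C\|X^\circ\|_2$, while $|\tau(X)|^2+\|X^\circ\|_2^2=1$ and $d\ge d_0$. Let
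\[
\mathcal F_L=\{X:\ \|X\|_2=1,\ \|X^\circ\|_2\ge\theta,\ \|X\|_4^4\le L\}.
\]

\begin{proposition}\label{prop:flat}
There is $c_2=c_2(\kappa)>0$ such that, with probability at least $1-d^{-n}$, for all integers $1\le L\le c_2d^{1/4}$ and all $X,Y\in\mathcal F_L$,
\[
\frac1d\sum_{i\in\cI}\|[S_iX,Y]\|_1\ge\frac cL.
\]
\end{proposition}

\begin{proof}
Fix $X,Y\in\mathcal F_L$ and $i\in\cI$, and define $Z,Z_0$ as in the previous proof. Unitary conjugation acts irreducibly on traceless matrices. So for every linear map $\mathcal M$ and every matrix $A$,
\[
\E\|\mathcal M(UAU^*)\|_2^2\ge\tfrac1N\|\mathcal M\Pi^\perp\|_\HS^2\,\|A^\circ\|_2^2.
\]
For $\mathcal M=[\cdot,Y]$ we have $\frac1N\|\mathcal M\Pi^\perp\|_\HS^2=2\|Y^\circ\|_2^2$. For $\mathcal M=\Pi^\perp(D_i\cdot D_i)$ this quantity is $\tau(D_i^2)^2-O(1/N)\ge1/5$. Since $\|Z^\circ\|_2\ge\|Z_0^\circ\|_2/4$, we get $\E\|[S_iX,Y]\|_2^2\ge c$.

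The inequality $\tau(ABAB)\le\tau(A^2B^2)$ for Hermitian $A,B$ gives $\E_U\|UZU^*Y\|_4^4\le\|Z\|_4^4\|Y\|_4^4$, and likewise for the product in the other order. Hence $\E\|[S_iX,Y]\|_4^4\le CL^2$. H\"older's inequality $\E\|\cdot\|_2^2\le(\E\|\cdot\|_1)^{2/3}(\E\|\cdot\|_4^4)^{1/3}$ now yields $\E\|[S_iX,Y]\|_1\ge c/L$.

By H\"older's inequality with exponents $2,4,4$, the average in the statement is a $C\sqrt{L/(dn)}$-Lipschitz function of $(U,V)$. By \ref{F1}, it falls below half its mean with probability at most $2e^{-cdn^2/L^3}$. It is also $C$-Lipschitz in $X$ and $Y$, so a net of $(CL)^{4n^2}$ pairs suffices. If $c_2$ is small, the union bound over the net and over $L$ is at most $2de^{-d^{1/4}n^2}\le d^{-n}$.
\end{proof}

Let $\Omega$ be the event on which the conclusions of Propositions \ref{prop:rank}, \ref{prop:comm} and \ref{prop:flat} hold. We now combine them.

\begin{proposition}\label{prop:key}
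Assume that $\cG$ and $\Omega$ hold. Let $|z|\le R$ and $0<\eta\le1$. Let $(X_k)_{k\in[m]}$ and $(Y_k)_{k\in[m]}$ be orthonormal right and left singular vectors of $T^h-z$ for its singular values in $[0,\eta]$. If $t=m/N>0$, then
\[
\eta+\frac1{N^2}\sum_{k,l\in[m]}\frac1d\sum_{i\in[d]}\|[T_iX_k,Y_l^*]\|_2^2\ \ge\ e^{-C/\sqrt t}.
\]
\end{proposition}

\begin{proof}
Let $X=m^{-1/2}\sum_k\omega_kX_k$ and $Y=m^{-1/2}\sum_k\omega_k'Y_k$, where the $\omega_k,\omega_k'$ are independent uniform phases. These are unit vectors with $\|(T^h-z)X\|_2\le\eta$ and $\|(T^h-z)^*Y\|_2\le\eta$. Completing $(X_k)$ to an orthonormal basis shows that $\sum_kX_kX_k^*$ and $\sum_kX_k^*X_k$ are $\preceq N\,\Id$. Both have normalized trace $m$, so
\[
\E_\omega\|X\|_4^4\le\frac1{m^2}\Big(\Big\|\sum_kX_kX_k^*\Big\|_2^2+\Big\|\sum_kX_k^*X_k\Big\|_2^2\Big)\le\frac2t.
\]
Thus $\|X\|_4^4,\|Y\|_4^4\le4/t$ with probability at least $1/4$. The second term in the statement equals $t^2\,\E_{\omega,\omega'}\frac1d\sum_i\|[T_iX,Y^*]\|_2^2$. Put $X'=QXQ/\|QXQ\|_2$, and note that $\|QXQ\|_2\ge1/4$. It therefore suffices to prove, whenever $\|X\|_4^4,\|Y\|_4^4\le4/t$, that
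\begin{equation}\label{eq:goal}
\eta+\frac1d\sum_{i\in\cI}\|[S_iX',Y^*]\|_2^2\ge e^{-C/\sqrt t}.
\end{equation}

We have $\|SX'\|_2,\|S^*Y\|_2\le4(R+1)\le8R$. By \eqref{eq:theta}, the matrices $X'$, $Y$ and $Y^*$ belong to $\mathcal F_L$ with $L=\lceil2^{18}/t\rceil$. If $L\le c_2d^{1/4}$, Proposition \ref{prop:flat} and the Cauchy--Schwarz inequality give \eqref{eq:goal}. So we may assume that
\begin{equation}\label{eq:dsmall}
d\le Ct^{-4}.
\end{equation}

Let $\mathcal C_k=\cR_k$ in the invariant model and $\mathcal C_k=\cZ_k$ in the isometry model. Define
\[
\mathcal AZ=SZ-zQ^{-1}ZQ^{-1},\qquad b_k=\dist(X',\mathcal C_k)+\eta\le2.
\]
Then $\|\mathcal A\|\le C\sqrt d$ and $\|\mathcal AX'\|_2\le4\eta$. For $k\le\alpha n$, let $Z$ be a point of $\mathcal C_{2k}$ nearest to $X'$. In both models $Q^{-1}ZQ^{-1}\in\cR_{2k}$. Also $\dist(Z,\mathcal C_k)\le3\eps_k(Z)$, trivially in the invariant model and by \eqref{eq:scalar} in the isometry model. Proposition \ref{prop:rank} gives
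\[
\dist(Z,\mathcal C_k)^{5/4}\le Cd\,\eps_{2k}(SZ)\le Cd\,\|\mathcal AZ\|_2\le Cd^{3/2}b_{2k}.
\]
Since $b_k\le b_{2k}+\dist(Z,\mathcal C_k)$, we get $b_{2k}\ge\gamma b_k^{5/4}$ with $\gamma=cd^{-3/2}\le1/2$. Equivalently,
\begin{equation}\label{eq:recursion}
\gamma^4b_{2k}\ge(\gamma^4b_k)^{5/4},\qquad1\le k\le\alpha n.
\end{equation}

To start the recursion, let $\lambda$ be the scalar part of a point of $\cR_k$ nearest to $X'$. Then $|\lambda|\le2$, and by the Cauchy--Schwarz inequality,
\[
\eps_k(X')^2\ge\|X'-\lambda\|_2^2-\frac1n\sum_{j<k}s_j(X'-\lambda)^2\ge\theta^2-9\sqrt{L(k-1)/n}.
\]
So $b_{k_0}\ge\theta/2$ for $k_0=\lceil ctn\rceil\le\alpha n$, if $c$ is small. Let $j$ be the least integer with $2^jk_0>\alpha n$. Then $2^j\le C/t$, and $(5/4)^j\le Ct^{-1/3}$ because $(5/4)^3<2$. By \eqref{eq:recursion} and \eqref{eq:dsmall},
\[
\rho'(X')+\eta\ge b_{2^jk_0}\ge\exp\big(-Ct^{-1/3}\log d\big)\ge e^{-C/\sqrt t}.
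\]
The same argument with $\mathcal A=(T^h-z)^*$ and $\mathcal C_k=\cR_k$ gives $\rho(Y^*)+\eta=\rho(Y)+\eta\ge e^{-C/\sqrt t}$. If $\eta\ge e^{-C/\sqrt t}/2$, then \eqref{eq:goal} holds with a larger constant. Otherwise $\rho'(X'),\rho(Y^*)\ge e^{-C/\sqrt t}/2$, and \eqref{eq:goal} follows from Proposition \ref{prop:comm} and \eqref{eq:dsmall}.
\end{proof}

\subsection{Small singular values of the deformed map}
We now make the deformation random. Let $\chi(s)=\min(1,(4-s)_+)$. Let $G_1,\ldots,G_d\in M_n(\CC)$ be independent of each other and of $(U,D,V)$, with density
\[
p(G)\propto\chi(\|G\|)^2\,e^{-n\tr G^*G}.
\]
Fix $0<\sigma\le\sigma_0$ and put $h_i=\Id+\sigma G_i$, so that $\|h_i-\Id\|\le4\sigma$. Constants do not depend on $\sigma$.

From now on, $\Prob$ and $\E$ are conditioned on $\cG$. This does not change the law of $(U,G)$ or its independence from $(D,V)$. Since $\cG$ has probability tending to $1$, Lemma \ref{lem:sv} remains valid and $\Prob(\Omega^c)\le6d^{-n}$.

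\begin{proposition}\label{prop:wegner}
For $|z|\le R$ and $0<\eta\le\sigma^2$,
\[
\E\big[\mathbf 1_\Omega\,\nu_{T^h-z}([0,\eta])\big]\le\frac C{\log^2(1/\eta)}.
\]
\end{proposition}

\begin{proof}
The map $A=T^h-z$ depends holomorphically on $h$. Let $\partial_{iab}$ be the complex derivative in the entry $(h_i)_{ab}$, and set
\[
f=\frac1N\log\det(A^*A+\eta^2),\qquad\mathcal Lf=\frac1n\sum_{i,a,b}\overline\partial_{iab}\partial_{iab}f.
\]
For each such derivative $\partial$,
\begin{align*}
\partial f&=\frac1N\Tr\big((A^*A+\eta^2)^{-1}A^*\,\partial A\big),\\
\overline\partial\partial f&=\frac{\eta^2}N\Tr\big((A^*A+\eta^2)^{-1}(\partial A)^*(AA^*+\eta^2)^{-1}\partial A\big)
\ge\frac1{4\eta^2N}\sum_{k,l\in[m]}|\langle Y_l,(\partial A)X_k\rangle|^2,
\end{align*}
with the notation of Proposition \ref{prop:key}. If $E_{ab}$ are the matrix units, then
\[
(\partial_{iab}A)X=\frac1{\sqrt d}\big[U_iE_{ab}h_i^{-1}U_i^*,\,T_iX\big].
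\]
Using $\tau(Y^*[M,Z])=\tau(M[Z,Y^*])$, we obtain
\[
\sum_{a,b}|\langle Y,(\partial_{iab}A)X\rangle|^2=\frac1{dn}\big\|h_i^{-1}U_i^*[T_iX,Y^*]\big\|_2^2\ge\frac1{4dn}\|[T_iX,Y^*]\|_2^2.
\]
Write $t=\nu_A([0,\eta])$, and read $e^{-C/\sqrt t}$ as $0$ when $t=0$. We always have $\mathcal Lf\ge0$, and Proposition \ref{prop:key} gives
\begin{equation}\label{eq:lower}
\mathbf 1_\Omega\,e^{-C/\sqrt t}\le\eta+16\eta^2\mathcal Lf.
\end{equation}

We bound $\E\mathcal Lf$ by integrating by parts in $G$. This is legitimate because $p$ is Lipschitz with compact support, and $f$ is smooth near that support. Let $\xi_i$ be the matrix with entries $-\frac1n\frac{\partial\log p}{\partial\overline{G}_{ab}}(G_i)$. Then
\[
\E\mathcal Lf=\frac1{\sigma N}\,\E\Tr\big((A^*A+\eta^2)^{-1}A^*\,\Xi\big),\qquad
\Xi X=\frac1{\sqrt d}\sum_i\big[U_i\xi_ih_i^{-1}U_i^*,\,T_iX\big].
\]
The function $\chi(\|G\|)$ is $1$-Lipschitz for $\|\cdot\|_\HS$, so $\|\xi_i\|\le4+2/(n\chi(\|G_i\|))$. A Ginibre matrix has norm at most $3$ with probability at least $1/2$, so $\E\chi(\|G_i\|)^{-2}\le2$. Hence $\E\|\xi_i\|^2\le C$. Commutators are traceless, so \eqref{eq:orth} and \eqref{eq:goodD} give $\frac1N\E\|\Xi\|_\HS^2\le C$. Since $\|(A^*A+\eta^2)^{-1}A^*\|\le1/(2\eta)$, we conclude that $\E\mathcal Lf\le C/(\sigma\eta)$.

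By \eqref{eq:lower}, $\E[\mathbf 1_\Omega e^{-C/\sqrt t}]\le C\eta/\sigma\le C\sqrt\eta$. By Markov's inequality, $\mathbf 1_\Omega e^{-C/\sqrt t}\le\eta^{1/4}$ except with probability $C\eta^{1/4}$. When this inequality holds, $\mathbf 1_\Omega t\le C/\log^2(1/\eta)$. As $t\le1$, the result follows.
\end{proof}

\subsection{Removing the deformation}
Let $\mathfrak m$ be the uniform probability measure on the disc $\{|z|\le R\}$. For $0<\eta\le1$, define
\[
u^h(z)=\int\log s\dd\nu_{T^h-z}(s)-\frac{\log d}{2N},\qquad
u_\eta^h(z)=\int\log(s\vee\eta)\dd\nu_{T^h-z}(s)-\frac{\log d}{2N}.
\]
We write $u,u_\eta$ when all $h_i=\Id$. The subtracted constant compensates for the largest singular value, and matters only when $d$ is huge. Indeed, suppose that $\|h_i^{\pm1}\|\le2$ and that $h$ is independent of $U$. Then \eqref{eq:normS} holds, so $\|T^h\|$ is of order $\sqrt d$. With $s_j=s_j(T^h-z)$ and $|z|\le R$, we get
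\begin{equation}\label{eq:top}
u_\eta^h(z)=\frac1N\sum_{j\ge2}\log(s_j\vee\eta)+O_\eta\Big(\frac1N\Big),\qquad
\frac1N\E\sum_{j\ge2}s_j^2\le\frac1N\E\|\Pi^\perp T^h-z\|_\HS^2\le C,
\end{equation}
where the last inequality uses \eqref{eq:orth}. In particular $\E u^h(z)\le\E u_1^h(z)\le C$.

The next lemma uses the fact that a subharmonic function which is invariant under translations in one direction is convex in the other, as in \cite{CKMYZ}.

\begin{lemma}\label{lem:convex}
For $h_i=\Id+\sigma G_i$ with $\sigma\le\min(\sigma_0,1/32)$,
\[
\E\int u^h\dm\le(1-16\sigma)\,\E\int u\dm+C\sigma.
\]
\end{lemma}

\begin{proof}
Write $h_i=O_ie^{\Lambda_i}$, with $O_i$ unitary and $\Lambda_i$ Hermitian. Then $\|\Lambda_i\|\le8\sigma$. For $\zeta\in\CC$, put $h(\zeta)=(e^{\zeta\Lambda_i})_{i\in[d]}$ and
\[
\varphi(\zeta)=\E\int u^{h(\zeta)}\dm.
\]
The function $\lambda\mapsto\int\log|\lambda-z|\dm(z)$ is continuous, and $\|T^{h(\zeta)}\|$ has a deterministic bound for $\zeta$ in a compact set. So $\varphi$ is finite and continuous. Since $\det(T^{h(\zeta)}-z)$ is entire in $\zeta$, Fubini's theorem shows that $\varphi$ is subharmonic.

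The map $T^h$ depends on $U_i$ and $h_i$ only through $U_ih_i$. Unitary factors on the left of $h_i$ can therefore be absorbed in $U_i$. It follows that $\varphi(\zeta)=\varphi(\operatorname{Re}\zeta)$ and $\varphi(1)=\E\int u^h\dm$. Thus $\varphi$ is convex on the real line, and
\[
\varphi(1)\le(1-16\sigma)\varphi(0)+16\sigma\,\varphi\big(1/(16\sigma)\big).
\]
Finally $\|e^{\pm\Lambda_i/(16\sigma)}\|\le e^{1/2}<2$, so $\varphi(1/(16\sigma))\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $v(z)=\int\log s\dd\nu_{x-z}(s)$ and $v_\eta(z)=\int\log(s\vee\eta)\dd\nu_{x-z}(s)$. By \eqref{eq:brown}, $v\in L^1(\mathfrak m)$. Hence, as $\eta\to0$,
\begin{equation}\label{eq:free}
\int(v_\eta-v)\dm\to0,\qquad\log(1/\eta)\int\nu_{x-z}([0,2\eta])\dm(z)\to0.
\end{equation}
By Lemma \ref{lem:sv} and the uniform integrability provided by \eqref{eq:top}, for each fixed $\eta$,
\begin{equation}\label{eq:regularized}
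\E\int|u_\eta-v_\eta|\dm\underset{n\to\infty}{\longrightarrow}0.
\end{equation}
Since $u\le u_\eta$, it follows that
\begin{equation}\label{eq:upper}
\E\int(u-v)_+\dm\underset{n\to\infty}{\longrightarrow}0.
\end{equation}

For the lower bound, fix a small $\sigma$ and take $\eta=\sqrt\sigma$. Conjugation by $h_i$ preserves the trace, so \eqref{eq:orth} gives $\frac1N\E\|T^h-T\|_\HS^2\le C\sigma^2$. By the Hoffman--Wielandt inequality,
\begin{equation}\label{eq:compare}
\E|u_\eta^h(z)-u_\eta(z)|\le C\sqrt\sigma,\qquad
\E\,\nu_{T^h-z}([0,\eta])\le\E\,\nu_{T-z}([0,2\eta])+C\sigma.
\end{equation}
Next, we have
\[
u_\eta^h(z)-u^h(z)=\int_0^\eta\nu_{T^h-z}([0,s])\,\frac{\mathrm ds}s\le I(z)+\frac32\log(1/\sigma)\,\nu_{T^h-z}([0,\eta]),
\]
where $I(z)$ is the part of the integral over $[0,\sigma^2]$. Proposition \ref{prop:wegner} gives $\E[\mathbf 1_\Omega I(z)]\le C/\log(1/\sigma)$. If $\lambda_j$ are the eigenvalues of $T^h$, we also have the deterministic bound
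\[
I(z)\le\int\log_+(1/s)\dd\nu_{T^h-z}(s)\le\log_+\|T^h-z\|+\frac1N\sum_j\log_+\frac1{|\lambda_j-z|}.
\]
So $\E[\mathbf 1_{\Omega^c}\int I\dm]\le Cd^{-n}\log d\to0$. Combining these estimates with \eqref{eq:regularized}, \eqref{eq:compare}, Lemma \ref{lem:sv} and $v_\eta\ge v$, we obtain
\begin{multline*}
\liminf_{n\to\infty}\E\int u^h\dm\ge\int v\dm-C\sqrt\sigma-\frac C{\log(1/\sigma)}\\
-\frac32\log(1/\sigma)\Big(C\sigma+\int\nu_{x-z}([0,2\sqrt\sigma])\dm(z)\Big).
\end{multline*}
By \eqref{eq:free}, the error terms tend to $0$ with $\sigma$. Lemma \ref{lem:convex} then gives $\liminf_n\E\int u\dm\ge\int v\dm$. Together with \eqref{eq:upper}, this proves
\[
\E\int|u-v|\dm\underset{n\to\infty}{\longrightarrow}0.
\]

The distributional Laplacians of $u$ and $v$ are $2\pi\mu_T$ and $2\pi\mu_x$. So $\int\psi\dd\mu_T\to\int\psi\dd\mu_x$ in probability for every smooth $\psi$ with compact support in $\{|z|<R\}$. Since $\mu_x$ is a probability measure with compact support in this open disc, $\mu_T$ converges weakly in probability to $\mu_x$. The conditioning on $\cG$ can be removed because $\cG$ has probability tending to $1$. Convergence in expectation follows by boundedness.
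\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[Haar isometries]
The isometry model is exactly trace-preserving. It is the channel obtained by coupling the system to a $d$-dimensional environment in a pure state through a Haar unitary. For $d=n^2$, its law is the flat measure on the convex set of all channels \cite{KNPPZ}. Theorem \ref{thm:main}\ref{part2} thus says that, for a uniformly chosen channel $\Phi$ on $M_n(\CC)$, the measure $\mu_{n\Phi}$ converges to $\mu_{\mathrm{circ}}$. This is the law predicted in \cite{BCSZ}.
\end{example}

\begin{example}[Ginibre matrices]
For independent Ginibre matrices $W_i$, the map $\Phi$ is trace-preserving on average. It is the transfer operator of a Gaussian matrix product state \cite{LPG}. The eigenvalues of $d^{-1/2}\sum_iW_i\otimes\overline W_i$ obey the circular law whenever $d\to\infty$. For fixed $d\ge d_0$, their limiting distribution is the Brown measure of $d^{-1/2}\sum_iw_i\otimes w_i$, where the $w_i$ are $*$-free circular elements.
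\end{example}

\begin{example}[Haar unitaries]
Let $\Phi(X)=\frac1d\sum_iU_iXU_i^*$, which is a unital channel. Assumptions \ref{A1}--\ref{A3} hold with $\kappa=1$, and the $w_i$ are $*$-free Haar unitaries. Every word in the $w_i,w_i^*$ has trace $0$ or $1$, so the $w_i\otimes w_i$ are again $*$-free Haar unitaries. The Brown measure of their sum is the oriented Kesten--McKay law, computed in \cite{HL}. For fixed $d\ge d_0$, the limit of $\mu_{\sqrt d\Phi}$ therefore has density
\[
\frac{d(d-1)}{\pi(d-|z|^2)^2}\,\mathbf 1_{|z|\le1}.
\]
For the matrix $d^{-1/2}\sum_iU_i$, without tensor product, this limit was obtained by Basak and Dembo \cite{BD}. When $d=d(n)\to\infty$, the limit is $\mu_{\mathrm{circ}}$.
\end{example}

\begin{example}[Unequal weights]
Let $\Psi(X)=\sum_ip_iU_iXU_i^*$ for a probability vector $(p_i)$, and let $r^2=\sum_ip_i^2$. Suppose that $d\to\infty$ and that $\sqrt d\sum_ip_i^3/r^3$ stays bounded, as happens when $\max_ip_i=O(1/d)$. The matrices $W_i=(\sqrt d\,p_i/r)^{1/2}U_i$ satisfy \ref{A1}--\ref{A3}, and the corresponding map $\sqrt d\,\Phi$ is $\Psi/r$. So the eigenvalues of $\Psi/r$ obey the circular law.
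\end{example}

\section{Perspectives}\label{sec:perspectives}

Theorem \ref{thm:main} does not cover fixed values $2\le d<d_0$, and the constant $d_0$ given by the proof is large. The restriction comes mainly from the union bounds in Sections \ref{sec:rank} and \ref{sec:comm}. Proposition \ref{prop:comm} treats all pairs of matrices, and for small $d$ one would presumably have to use again the equation satisfied by the null vectors.

The convexity step transfers only the averaged log-determinant from the deformed map to the channel. It gives neither a local law nor a polynomial lower bound on the least singular value of $\sqrt d\,\Phi-z$. The quantitative invertibility problem raised in \cite[Section 5]{LOSY} is thus bypassed here, and not solved.

Finally, the self-adjoint theorem of \cite{LOSY} needs no unitary invariance, whereas our proof uses it throughout. Kraus operators with independent non-Gaussian entries would be the natural next case.

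\end{document}
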